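\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}

\begin{document}
\title{Sharp Log-Log Estimates for the $H^\infty(\B_n)$ Corona Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For holomorphic data $\delta\le|g|\le1$ on the unit ball, with any number of generators, we solve $\sum f_jg_j=h$ with $\|f\|_{H^p}\le C(\log p)^\gamma\|h\|_\infty$ for all $p\ge2$ at once. Here $\gamma=\log_2(1/\delta)+A$ and $A$ is absolute. In particular $f$ is doubly exponentially integrable. For $n\ge3$ the exponent is optimal up to an additive absolute constant. The examples that show this have two generators and no solution in the Bloch space. Hence the $BMOA$ theorem stated by Costea, Sawyer and Wick is false, and our estimate replaces it. The proofs use a hierarchy of martingale inequalities and a random walk on a curve along which the data are constant. Dimension two is treated at the end.
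\end{abstract}
\maketitle

\section{Introduction}

Carleson's corona theorem of 1962 \cite{Car} says that finitely many functions in $H^\infty(\mathbb D)$ whose moduli are jointly bounded below generate the whole algebra. On the ball $\B_n$ the corresponding problem starts from $h\in H^\infty(\B_n)$ and a holomorphic $g=(g_j)_{j\ge1}$ with
\begin{equation}\label{data}
0<\delta\le|g(z)|=\Big(\sum_j|g_j(z)|^2\Big)^{1/2}\le1,\qquad z\in\B_n .
\end{equation}
It asks how small a holomorphic solution $f$ of
\begin{equation}\label{bez}
f\cdot g=\sum_jf_jg_j=h
\end{equation}
can be.

For $n>1$, Varopoulos \cite{Var} proved $BMO$ estimates for the $\bar\partial$ equation attached to two generators. Andersson and Carlsson \cite{AnCa} allowed any number of generators and found solutions in $H^\infty\cdot BMO$. These satisfy $\|f\|_{H^p}\le Cp$, are exponentially integrable, and grow at most like $\log\frac1{1-|z|}$. Costea, Sawyer and Wick \cite[Theorem 1]{CSW} then stated that there is always a solution with $\|f\|_{BMOA}\le C_{n,\delta}\|h\|_\infty$. In the other direction, a recent preprint of Pan, Wang and Yu \cite{PWY} gives, for each $n\ge2$, two generators for which $f\cdot g=1$ has no bounded solution.

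We show that the best solution is far smaller than the $BMO$ bounds suggest, and that it nevertheless need not lie in $BMOA$. Let $\varphi_a$ be the involution of $\B_n$ exchanging $a$ and $0$, and put
\[
\widetilde Df(a)=D(f\circ\varphi_a)(0),\qquad \Theta(r)=\log\log\frac{e^e}{1-r}.
\]
In the next two theorems $A$ is an absolute constant.

\begin{theorem}\label{upper}
Let $g$ satisfy \eqref{data} and put $\gamma=\log_2(1/\delta)+A$. For each $h\in H^\infty(\B_n)$ there is a holomorphic solution $f$ of \eqref{bez} such that
\begin{equation}\label{Hp}
\|f\|_{H^p(\B_n;\ell^2)}\le C_{n,\delta}(\log p)^\gamma\|h\|_\infty\qquad\text{for all }2\le p<\infty .
\end{equation}
\end{theorem}

Take $\|h\|_\infty=1$. By Chebyshev's inequality, the part of the sphere where $|f|>t$ has measure at most $\exp(-\exp(ct^{1/\gamma}))$ for large $t$. The choice $p=\log\frac{e^e}{1-|a|}$ gives
\begin{equation}\label{osc}
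|f(a)|+\|f\circ\varphi_a-f(a)\|_{H^2}\le C_{n,\delta}\,\Theta(|a|)^\gamma .
\end{equation}
The supremum of the second term over $a$ is the $BMOA$ seminorm.

\begin{theorem}\label{lower}
Let $n\ge3$ and $0<\delta<2^{-A}$. There is $g=(g_1,g_2)$ satisfying \eqref{data} such that every holomorphic solution of $f\cdot g=1$ satisfies
\[
\max_{|z|\le r}|\widetilde Df(z)|\ge c_\delta\,\Theta(r)^{\log_2(1/\delta)-A}
\]
for all $r$ close to $1$. In particular no solution lies in the Bloch space or in $BMOA$.
\end{theorem}

By Cauchy's estimates, the optimal exponent in \eqref{Hp}, and for each of the two terms in \eqref{osc}, is therefore $\log_2(1/\delta)+O(1)$ when $n\ge3$. No single power of $\Theta$ serves all corona data. Theorem \ref{lower} disproves \cite[Theorem 1]{CSW} for $n\ge3$, and Section \ref{two} deduces the same for $n=2$ from \cite{PWY}. We do not determine the $O(1)$ term, nor the optimal growth when $n=2$.

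Theorem \ref{upper} is proved by duality against measures, as in \cite{Am,TW}. We observe a point drawn from the measure at finer and finer scales and follow the conditional moments of $g$. Each additional moment replaces the number $R$ of relevant scales by $\sqrt R$, at the cost of a factor $C/\delta$. Thus about $\log_2\log R$ moments are needed, which explains the exponent.

For Theorem \ref{lower} we build data that are constant on a curve and uniformly transverse along it, in the sense of Donaldson \cite{Do} and Auroux \cite{Au}. A random walk on the curve makes the Taylor coefficients of any solution nearly constant, one order for each square root. The idea of forcing common Taylor coefficients along such curves appears in \cite{PWY}. Our construction and estimates do not use that paper.

\section{Preliminaries}

\subsection{Geometry of the ball}
See \cite{Ru,Zhu} for background. Write $\Sp=\partial\B_n$, and let $\sigma$ and $V$ be normalized surface and volume measure. The dot product of vectors or matrices is bilinear, and tensors carry the Hilbert--Schmidt norm. Put
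\[
\rho(z,w)=|1-\langle z,w\rangle|,\qquad d=\rho^{1/2},\qquad D(a)=\varphi_a(\tfrac12\B_n),
\]
\[
\beta(z,w)=1+\log\frac{\rho(z,w)^2}{(1-|z|^2)(1-|w|^2)} .
\]
The function $d$ satisfies the triangle inequality on the closed ball, and $\beta$ is comparable to one plus the Bergman distance.

By Christ's theorem \cite{Ch} there are nested partitions $\D_k$ of $\Sp$ into cubes, up to null sets, with $\D_0=\{\Sp\}$. Each $Q\in\D_k$ contains a $\rho$-ball of radius $c2^{-k}$ about a point $\zeta_Q$, has $\rho$-diameter at most $C2^{-k}$, and satisfies
\begin{equation}\label{thin}
\sigma\{\zeta\in Q:\rho(\zeta,\Sp\setminus Q)\le t2^{-k}\}\le Ct^c\sigma(Q),\qquad t>0 .
\end{equation}
Cubes are labelled by their generation $k$. Put $y_Q=(1-2^{-k})\zeta_Q$, and let $\langle\cdot\rangle_Q$ denote the mean over $Q$. Fix a nonnegative partition of unity $(\chi_Q)_{Q\in\D_k}$ such that $\chi_Q$ is supported where $\rho(\cdot,\zeta_Q)\le C2^{-k}$ and is $C2^{k/2}$-Lipschitz for $d$.

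\subsection{The solution of Andersson and Carlsson}
We use the $H^\infty\cdot BMO$ estimate of \cite{AnCa} in the form in which it is proved. See (4.5), (4.6) and (5.3) there, and the account in \cite[Section 4]{CSW}.

\begin{theorem}[Andersson and Carlsson]\label{AC}
Let $g$ be $\C^N$-valued, holomorphic near $\overline{\B_n}$, and satisfy \eqref{data}. There is $F\in H^2(\B_n;\C^N)$ with $F\cdot g=1$ and boundary values
\[
F=\bar g/|g|^2-\Gamma g,
\]
where $\Gamma$ takes values in the antisymmetric matrices and $\|\Gamma\|_{BMO(\Sp)}\le C_{n,\delta}$, independently of $N$.
\end{theorem}

If $\Gamma'$ is a constant antisymmetric matrix, then $F+\Gamma'g$ is another solution. Its modulus is at most $1/\delta$ plus the Poisson--Szeg\H{o} integral of $|\Gamma-\Gamma'|$. The usual estimates for means of $BMO$ functions give
\begin{equation}\label{local}
|F(w)+\Gamma'g(w)|\le C\beta(w,y_Q)\qquad\text{if }|\Gamma'-\langle\Gamma\rangle_Q|\le C .
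\end{equation}

\subsection{A martingale inequality}
For $x,t\ge0$ put $q(x,t)=t^2/(x+t)$, with $q(0,0)=0$. This function is increasing and convex in $t$. The following bounds are elementary:
\begin{equation}\label{q}
\begin{gathered}
q(x,t)\le t\le x+2q(x,t),\qquad t\min(1,t/x)\le2q(x,t),\\
q(x,s+t)\le2q(x,s)+2q(x,t),\\
q(x',t)\le6q(x,t)+6q(x,|x-x'|),\\
x\le Kt\ \Longrightarrow\ x+t\le(K+1)^2q(x,t).
\end{gathered}
\end{equation}
We write $\E_i$ for conditional expectation at time $i$.

\begin{lemma}\label{entropy}
Let $R\ge2$ and $B\ge1$. Let $M_{i+1}=M_i+\Delta_i+e_i$, $0\le i<R$, be adapted and Hilbert space valued, with $\E_i\Delta_i=0$. If all $M_i$ and $M_i+\Delta_i$ have norm at most $B$, then
\[
\sum_{i<R}\E\,q(|M_i|,|\Delta_i|)\le C\log(BR)\Big(B+\sum_{i<R}\E|e_i|\Big)
\]
with $C$ absolute.
\end{lemma}

\textbf{Proof}: Put $u(M)=(|M|^2+R^{-2})^{1/2}$ and $\Psi=u\log(Ru)\ge0$. On the ball of radius $B$, the function $\Psi$ is $C\log(BR)$-Lipschitz and at most $CB\log(BR)$. Its second derivative in a direction $v$ is
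\[
(1+\log(Ru))\frac{|v|^2-(u')^2}u+\frac{(u')^2}u\ge\frac{|v|^2}u .
\]
Hence
\[
\Psi(M+\Delta)-\Psi(M)-\Psi'(M)\Delta\ge\tfrac12q(|M|+R^{-1},|\Delta|)\ge\tfrac14\big(q(|M|,|\Delta|)-R^{-1}\big).
\]
Take expectations and sum. \qed

\section{Carleson Measures and Random Sampling}

In this section and the next, $g,F,\Gamma$ are as in Theorem \ref{AC}, and constants depend only on $n$ and $\delta$.

\subsection{Counting the relevant scales}
Declare $\Sp$ a stopping cube. The stopping children of a stopping cube $Q^*$ are the maximal cubes $Q\subset Q^*$ with $|\langle\Gamma\rangle_Q-\langle\Gamma\rangle_{Q^*}|>C$. We choose $C$ so that they cover at most half of $Q^*$. Let $\Gamma_Q$ be the mean of $\Gamma$ over the smallest stopping cube containing $Q$. Then $|\Gamma_Q-\langle\Gamma\rangle_Q|\le C$.

If $Q\in\D_k$, $Q'\in\D_{k-1}$ and $\chi_Q\chi_{Q'}\not\equiv0$, then $|\Gamma_Q-\Gamma_{Q'}|\le C$. Call $Q$ \emph{active} if $\Gamma_Q\ne\Gamma_{Q'}$ for some such $Q'$. Put $\kappa_k(\zeta,\xi)=(1+2^k\rho(\zeta,\xi))^{-1}$ and
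\[
\nu_k(\zeta)=c\sum_{Q\in\D_k\text{ active}}\kappa_k(\zeta,\zeta_Q)^{n+1/16},\qquad \N_k=\sum_{j\le k}\nu_j,\qquad \N=\N_\infty,
\]
with $c$ so small that $\nu_k\le1$. Note that $\nu_k(\zeta)\approx\nu_k(\xi)$ when $\rho(\zeta,\xi)\le C2^{-k}$.

\begin{lemma}\label{clock}
We have $\|\N\|_p\le Cp$ for $p\ge2$. Moreover, for $t\ge1$ and $\zeta\in\Sp$,
\begin{equation}\label{sum}
\sum_k\ \sum_{Q\in\D_k:\ \N_k(\zeta_Q)\le t}\nu_k(\zeta_Q)\,\kappa_k(\zeta,\zeta_Q)^{n+1/8}\le Ct .
\end{equation}
\end{lemma}

\textbf{Proof}: The stopping cubes satisfy the Carleson condition $\sum_{Q\subset Q_0}\sigma(Q)\le C\sigma(Q_0)$. We claim that the active cubes do too.

Let $Q\subset Q_0$ be active, not stopping, and of later generation than $Q_0$. Let $\widehat Q$ be its parent. Then $\Gamma_{\widehat Q}\ne\Gamma_{Q'}$, so some stopping cube $Q^*$ contains exactly one of $\widehat Q$ and $Q'$. If $Q^*$ is not of later generation than $Q_0$, then $Q_0$ has the same property, and we use it as $Q^*$. By \eqref{thin}, the cubes $Q$ attached in this way to a given $Q^*$ have total measure at most $C\sigma(Q^*)$. All the $Q^*$ lie in a fixed dilate of $Q_0$, so the claim follows.

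For $u\ge0$, with maximal function $\mathcal Mu$, we obtain
\[
\int\N u\,d\sigma\le C\sum_{Q\text{ active}}\sigma(Q)\inf_Q\mathcal Mu\le C\int\mathcal Mu\,d\sigma\le Cp\|u\|_{p'} .
\]

The proof of \eqref{sum} is a summation in the spirit of Jones \cite{Jo}. For a cube in the sum, let $2^{-s-1}<\kappa_k(\zeta,\zeta_Q)\le2^{-s}$. Then $\nu_j(\zeta)\le C\nu_j(\zeta_Q)$ for $j\le k-s$, so $\N_k(\zeta)\le C't+s$. Also
\[
\sum_{Q\in\D_k}\nu_k(\zeta_Q)\kappa_k(\zeta,\zeta_Q)^{n+1/16}\le C\nu_k(\zeta).
\]
Thus the left side of \eqref{sum} is at most
\[
C\sum_k\nu_k(\zeta)2^{-(\N_k(\zeta)-C't)_+/16}\le C\int_0^\infty2^{-(x-C't)_+/16}dx\le Ct.\qed
\]

\subsection{The dual problem}
Let $\psi\in L^2(\Sp;\C^N)$ satisfy $\int|\psi|\,d\sigma=1$ and
\begin{equation}\label{psi}
\int u\cdot\psi\,d\sigma=0\qquad\text{whenever }u\in H^2(\B_n;\C^N)\text{ and }u\cdot g=0 .
\end{equation}
Let $Z\in\Sp$ be a random point with law $|\psi|\,d\sigma$, and put
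\[
\phi=\frac{\psi(Z)}{|\psi(Z)|},\qquad \Phi=\tfrac12\big(\phi\otimes g(Z)-g(Z)\otimes\phi\big).
\]
Then $|\Phi|\le1$. Applying \eqref{psi} to $U(g_ie_j-g_je_i)$ gives
\begin{equation}\label{ann}
\E[U(Z)\Phi]=0\qquad\text{for all }U\in H^2(\B_n).
\end{equation}
Since $(\Gamma g)\cdot\phi=\Gamma\cdot\Phi$ at $Z$, we also have
\begin{equation}\label{goal}
\Big|\int F\cdot\psi\,d\sigma\Big|\le\delta^{-1}+|\E[\Gamma(Z)\cdot\Phi]| .
\end{equation}

\subsection{Sampling}
Given $Z$, choose cubes $Q_k\in\D_k$ independently, with $Q_k=Q$ having probability $\chi_Q(Z)$. Let $\theta$ be uniform on $(0,1)$ and independent of everything else. Let $\mathcal F_k$ be generated by $\theta,Q_0,\dots,Q_k$. The point $Z$ is $\mathcal F_\infty$-measurable. For integers $t\ge1$ put
\[
T_k=\sum_{j\le k}\nu_j(\zeta_{Q_j}),\qquad \tau(t)=\inf\{k:T_k\ge t+\theta\}\le\infty .
\]
Then $T_k\approx\N_k(Z)\approx\N_k(\zeta_{Q_k})$, and $|\Gamma_{Q_k}-\Gamma_{Q_j}|\le C(T_k-T_j)$ for $j\le k$.

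Almost surely $\N(Z)<\infty$, so $\Gamma_{Q_k}$ is eventually equal to a matrix $\Gamma_{Q_\infty}$. Lebesgue differentiation gives $|\Gamma_{Q_\infty}-\Gamma(Z)|\le C$. Since $\nu_k\le1$, for $t'>t$ we have
\begin{equation}\label{steps}
\tau(t')\ge\tau(t)+t'-t-1,\qquad |\Gamma_{Q_{\tau(t')}}-\Gamma_{Q_{\tau(t)}}|\le C(t'-t).
\end{equation}

The next lemma lets us evaluate a holomorphic factor at a point that becomes known after a short delay. Fix integers $t,L\ge1$ and write $\tau=\tau(t)$. Put
\begin{equation}\label{X}
X=(1-2^{-\tau-L})\zeta_{Q_{\tau+2L}}\ \text{ if }\tau<\infty,\qquad X=Z\ \text{ if }\tau=\infty .
\end{equation}

\begin{lemma}\label{delay}
Let $u,v$ be $\mathcal F_\tau$-measurable random holomorphic functions with values in finite dimensional Hilbert spaces. Suppose that on each event $\{\tau=k\}$, $k<\infty$, the $H^2$ norm of $u$ is bounded, $|u|\le\beta(\cdot,y_{Q_k})$ and $|v|\le1$. Let $\mathcal B$ be an $\mathcal F_\tau$-measurable bilinear map into the $N\times N$ matrices, with $|\mathcal B(x,y)|\le|x||y|$. Then $|u(X)|\le CL$ on $\{\tau<\infty\}$, and
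\[
\sum_{k<\infty}\Big|\E\big[1_{\{\tau=k\}}\mathcal B(u(Z)-u(X),v(Z))\cdot\Phi\big]\Big|\le Ct\,2^{-L/4}.
\]
\end{lemma}

\textbf{Proof}: On $\{\tau=k\}$ put $r=1-2^{-k-L}$. We have $\beta(X,y_{Q_k})\le CL$ and $|\varphi_X(rZ)|\le C2^{-L/2}$. Hence $|u(X)|\le CL$ and $|u(X)-u(rZ)|\le CL2^{-L/2}$, and we may replace $X$ by $rZ$.

With $x=(1-r)/(1-|w|)$, the Bergman distance from $w$ to $rw$ is at most $C\log(1+x)$. Cauchy's estimates then give
\[
|u(w)-u(rw)|\le Cx^{1/4}\beta(w,y_{Q_k}).
\]
Fix a history $\omega=(Q_0,\dots,Q_k)$. The values of $\theta$ giving $\tau=k$ have measure at most $\nu_k(\zeta_{Q_k})$, and there are none unless $\N_k(\zeta_{Q_k})\le Ct$. Integrating $\mathcal B(u-u(r\,\cdot),v)$ over these values gives a matrix function $U_\omega\in H^2$ with
\[
|U_\omega(w)|\le\frac{C2^{-L/4}\,c_{Q_k}\,\beta(w,y_{Q_k})}{(2^k(1-|w|))^{1/4}},\qquad c_Q=\nu_k(\zeta_Q)1_{\{\N_k(\zeta_Q)\le Ct\}} .
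\]
The $k$th expectation is $\E[\sum_\omega p_\omega(Z)U_\omega(Z)\cdot\Phi]$, where $p_\omega=\prod_{j\le k}\chi_{Q_j}$.

Write $w'=w/|w|$, and let $\widetilde U$ be the Bergman projection of $\sum_\omega p_\omega(w')U_\omega(w)$. For $\zeta\in\Sp$ and $0<s<1$, the reproducing formula gives
\begin{equation}\label{comm}
\sum_\omega p_\omega(\zeta)U_\omega(s\zeta)-\widetilde U(s\zeta)=\int\frac{\sum_\omega(p_\omega(\zeta)-p_\omega(w'))U_\omega(w)}{(1-\langle s\zeta,w\rangle)^{n+1}}\,dV(w).
\end{equation}
Comparing the product measures one factor at a time, we get
\[
\sum_\omega|p_\omega(\zeta)-p_\omega(w')|\le C\min(1,2^k\rho(\zeta,w'))^{1/2}.
\]
A history ending in $Q$ contributes only if $\zeta$ or $w'$ lies in the support of $\chi_Q$. So \eqref{comm} is bounded by $C2^{-L/4}\sum_Qc_QI_Q$, where
\[
I_Q=\int\frac{\min(1,2^k\rho(\zeta,w'))^{1/2}\,\beta(w,y_Q)}{\rho(\zeta,w)^{n+1}(2^k(1-|w|))^{1/4}}\,dV(w)
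\]
and the integral is over the $w$ that contribute.

If $\rho(\zeta,\zeta_Q)\le C2^{-k}$, the region $\rho(\zeta,w)\approx2^{j-k}$, $j\in\mathbb Z$, contributes at most $C(1+|j|)2^{-|j|/4}$. Hence $I_Q\le C$. If instead $2^k\rho(\zeta,\zeta_Q)=\lambda$ is large, then $w'$ lies in the support of $\chi_Q$, and
\[
I_Q\le C\int_0^\infty\frac{x^{-1/4}(1+|\log x|)}{(\lambda+x)^{n+1}}\,dx\le C\lambda^{-n-1/8}.
\]
In both cases $I_Q\le C\kappa_k(\zeta,\zeta_Q)^{n+1/8}$. By \eqref{ann}, $\E[\widetilde U(sZ)\cdot\Phi]=0$. Let $s\to1$, sum over $k$, and apply \eqref{sum}. \qed

\section{Proof of Theorem \ref{upper}}

For $m\ge3$ put $R_m=2^{2^m}$ and $L_m=40\cdot2^m$. Define $t_3=1$ and $t_{m+1}=t_m+R_m(2L_m+1)$.

\begin{proposition}\label{phase}
There is an absolute constant $A_0\ge2$ such that
\[
\big|\E[(\Gamma_{Q_{\tau(t_{m+1})}}-\Gamma_{Q_{\tau(t_m)}})\cdot\Phi]\big|\le C(A_0/\delta)^m\,\mathbb P(\tau(t_m)<\infty)+CR_m^{-1/2}.
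\]
\end{proposition}

\textbf{Proof}: Write $R=R_m$ and $L=L_m$. The difference vanishes unless $\tau(t_m)<\infty$. If this event has probability at most $R^{-2}$, then \eqref{steps} suffices. Otherwise we condition on it.

In this proof $a\lesssim b$ means $a\le C_{n,\delta}A_1^mb$ for some absolute $A_1$. In particular $L\lesssim1$ and $\log R\lesssim1$. For $0\le i\le R+2$ put
\[
\tau_i=\tau(t_m+i(2L+1)),\qquad \Gamma_i=\Gamma_{Q_{\tau_i}},\qquad F_i=F+\Gamma_ig,
\]
and let $\E_i$ refer to $\mathcal F_{\tau_i}$. We must prove $|\E[(\Gamma_R-\Gamma_0)\cdot\Phi]|\lesssim\delta^{-m}$.

Let $X_i$ be given by \eqref{X} with $\tau=\tau_i$. By \eqref{steps} it is known at time $i+1$. All thresholds are at most $CR^3$, so after the conditioning the error in Lemma \ref{delay} is at most $CR^{-5}$.

\emph{Step 1: the moments.} Write $\lambda_i(G)=\E_i[G(Z)\otimes\Phi]$, and for $|a|\le1$ put
\[
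M_i=\big(\lambda_i(g^{\otimes j})\big)_{0\le j\le m},\qquad x_i=|M_i|,\qquad \pi_i^j(a)=\lambda_i\big((g-a)^{\otimes j}\big).
\]
Then $M_i$ is a martingale bounded by $m+1$. The tensor $\pi_i^j(a)$ is a linear function of $M_i$ of norm at most $2^j$, and its derivative in $a$ has norm at most $j|\pi_i^{j-1}(a)|$. Set
\[
a_i=\E_ig(X_i),\qquad \pi_i^j=\pi_i^j(a_i),\qquad \Delta_i^j=\pi_{i+1}^j(a_i)-\pi_i^j .
\]

Apply Lemma \ref{delay} to $g-a_i$ and $(g-a_i)^{\otimes j}$, with $\mathcal B$ the contraction against an arbitrary unit tensor known at time $i$. It shows that $\pi_i^{j+1}$ is close in $L^1$ to
\[
\E_i[(g(X_i)-a_i)\otimes\pi_{i+1}^j(a_i)]=\E_i[(g(X_i)-a_i)\otimes\Delta_i^j].
\]
So there are adapted $\eta_i\ge0$ with $\E\eta_i\lesssim R^{-5}$ and
\begin{equation}\label{key}
|\pi_i^{j+1}|\le2\E_i|\Delta_i^j|+\eta_i,\qquad0\le j<m .
\end{equation}

Suppose that $|a_i|\le5\delta/8$. Then $\tau_i<\infty$, and $(g-a_i)/2$ satisfies \eqref{data} with $3\delta/16$ in place of $\delta$. By \eqref{local} there is $u$ with $u\cdot(g-a_i)=1$ and $|u|\le C\beta(\cdot,y_{Q_{\tau_i}})$. On each event $\{\tau_i=k\}$ only finitely many such $u$ are needed. After enlarging $\eta_i$, Lemma \ref{delay} gives
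\begin{equation}\label{small}
|\lambda_i(1)|\le CL\,\E_i|\pi_{i+1}^1(a_i)|+\eta_i\qquad\text{if }|a_i|\le5\delta/8 .
\end{equation}

Put $d_i=|M_{i+1}-M_i|$ and $D_i=\E_id_i+\eta_i$. By \eqref{key}, and by expanding $g=a_i+(g-a_i)$,
\begin{equation}\label{first}
|\pi_i^j|\lesssim D_i\quad(1\le j\le m),\qquad x_i\lesssim|\lambda_i(1)|+D_i .
\end{equation}
Since $(a_{i'}-a_i)\otimes\lambda_i(1)=\pi_i^1-\pi_i^1(a_{i'})$, it follows that
\begin{equation}\label{move}
|a_{i'}-a_i|\,x_i\lesssim|M_{i'}-M_i|+D_i+D_{i'} .
\end{equation}

Let $B_i=d_i+d_{i+1}+D_i+D_{i+1}$ and $\epsilon_i=q(x_i,B_i)$. Lemma \ref{entropy} for $M_i$, Jensen's inequality and \eqref{q} give
\begin{equation}\label{eps}
\sum_{i\le R}\E\epsilon_i\lesssim1 .
\end{equation}
By \eqref{move}, $|a_{i+1}-a_i|\lesssim\min(1,B_i/x_i)$. Let $a$ lie on the segment $[a_i,a_{i+1}]$, let $i'\in\{i+1,i+2\}$, and let $1\le j\le m$. Then
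\[
|\pi_{i'}^j(a)|\lesssim d_i+d_{i+1}+|a_{i+1}-a_i|x_i+|\pi_i^j|\lesssim B_i ,
\]
and therefore
\begin{equation}\label{second}
|a_{i+1}-a_i|\,|\pi_{i'}^j(a)|\lesssim\epsilon_i .
\end{equation}

\emph{Step 2: repeated square roots.} Let $2\le j<m$. By \eqref{second},
\[
|\pi_{i+1}^j-\pi_i^j-\Delta_i^j|\lesssim\epsilon_i .
\]
Lemma \ref{entropy} and \eqref{eps} provide a number $K$, independent of $j$, with $1\le K\lesssim1$ and
\[
\sum_{i\le R}\E\,q(|\pi_i^j|,|\Delta_i^j|)\le K,\qquad \sum_{i\le R}\E\eta_i\le K .
\]
Put $u_j=\sum_{i\le R}\E|\pi_i^j|$ and $\Sigma=\sum_{i\le R}\E|\Delta_i^j|$. The Cauchy--Schwarz inequality gives $\Sigma^2\le K(u_j+\Sigma)$. Then \eqref{key} yields
\[
u_{j+1}\le3K+2\sqrt{Ku_j}.
\]
Hence $U_j=\max(1,u_j/(25K))$ satisfies $U_{j+1}\le U_j^{1/2}$. Since $U_2\le R$, we get $U_m\le R^{2^{2-m}}=16$. Thus
\begin{equation}\label{top}
\sum_{i\le R}\E|\pi_i^m|\lesssim1 .
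\end{equation}

\emph{Step 3: a polynomial that follows $a_i$.} Put $b_0=a_0$. If $|a_{i+1}-b_i|\le\delta/8$, put $b_{i+1}=b_i$. Otherwise put $b_{i+1}=a_{i+1}$ and call $i+1$ a \emph{reset}. When $|b_i|\ge\delta/2$, define the polynomials
\[
P_i(w)=\Big(1-\frac{\langle w,b_i\rangle}{\langle a_i,b_i\rangle}\Big)^m,\qquad s_i(w)=\frac{1-P_i(w)}{\langle w,b_i\rangle}.
\]
When $|b_i|<\delta/2$, put $P_i=1$ and $s_i=0$. Below, these polynomials are composed with $g$.

If $|b|\ge\delta/2$ and $|a-b|\le\delta/8$, then $|\langle a,b\rangle|\ge\frac34|b|^2$. So $1-\langle w,b\rangle/\langle a,b\rangle$ is a linear functional of $w-a$ of norm at most $3/\delta$. In particular $|s_i|\lesssim\delta^{-m}$.

If $|b_i|\ge\delta/2$, then $|\lambda_i(P_i)|\le(3/\delta)^m|\pi_i^m|$. Otherwise \eqref{small} and \eqref{first} give $x_i\lesssim D_i$, so $|\lambda_i(P_i)|\le x_i\lesssim\epsilon_i$ by \eqref{q}. Hence
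\begin{equation}\label{P}
\sum_{i\le R}\E|\lambda_i(P_i)|\lesssim\delta^{-m}.
\end{equation}

Let $\ell_i=|\lambda_{i+2}(s_i)|+|\lambda_{i+2}(s_{i+1})|$ if $i+1$ is a reset, and $\ell_i=|\lambda_{i+2}(s_i-s_{i+1})|$ otherwise. We claim that
\begin{equation}\label{ell}
\sum_{i<R}\E\ell_i\lesssim\delta^{-m}.
\end{equation}
The derivative of $(1-(1-x/y)^m)/x$ in $y$ is $-my^{-2}(1-x/y)^{m-1}$. So when there is no reset, \eqref{second} with $j=m-1$ gives $\ell_i\lesssim\delta^{-m}\epsilon_i$. At a reset,
\[
\ell_i\lesssim\delta^{-m}x_{i+2}\lesssim\delta^{-m}(x_{i+1}+\epsilon_{i+1}).
\]
Let $i<i'$ be consecutive resets, counting $0$ as one. Then $|a_{i'}-a_i|>\delta/8$, so \eqref{move} and \eqref{q} give
\[
x_{i'}\lesssim q(x_i,|M_{i'}-M_i|)+\epsilon_i+\epsilon_{i'} .
\]
Apply Lemma \ref{entropy} to $M$ sampled at the resets and stopped at $R$. Together with \eqref{eps}, this proves \eqref{ell}.

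\emph{Step 4: summation by parts.} Put $S_i=s_i\overline{b_i}$, so that $S_i\cdot g=1-P_i$. For an antisymmetric matrix $\Gamma'$ and a vector $S$, we have at $Z$
\[
2(\Gamma'g\otimes S)\cdot\Phi=(S\cdot g)\,\Gamma'\cdot\Phi .
\]
Take $\Gamma'=\Gamma_{i+1}-\Gamma_i$ and $S=S_{i+1}$, and sum over $i$:
\begin{align*}
(\Gamma_R-\Gamma_0)\cdot\Phi={}&\sum_{i<R}P_{i+1}(\Gamma_{i+1}-\Gamma_i)\cdot\Phi+2\sum_{i<R}\big(F_i\otimes(S_i-S_{i+1})\big)\cdot\Phi\\
&+2(F_R\otimes S_R-F_0\otimes S_0)\cdot\Phi .
\end{align*}
The expectation of the first sum is $\lesssim\delta^{-m}$ by \eqref{steps} and \eqref{P}.

By \eqref{local} and \eqref{steps}, $|F_i|\lesssim\beta(\cdot,y_{Q_{\tau_{i+1}}})$ when $\tau_{i+1}<\infty$. Also $|F_i(X_{i+1})|\lesssim1$, even when $\tau_{i+1}=\infty$. Lemma \ref{delay} at time $\tau_{i+1}$ replaces $F_i(Z)$ by $F_i(X_{i+1})$. Conditioning at time $i+2$ then shows that the $i$th term of the second sum has expectation $\lesssim\E\ell_i+\delta^{-m}R^{-5}$. Now use \eqref{ell}. In the same way, Lemma \ref{delay} at times $\tau_0$ and $\tau_R$ shows that the last line has expectation $\lesssim\delta^{-m}$. \qed

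\medskip
\textbf{Proof} (of Theorem \ref{upper}): We may take $h=1$. First let $g$ be as in Theorem \ref{AC}. By \eqref{ann}, $\E[\Gamma_{\Sp}\cdot\Phi]=0$. Also $|\Gamma_{Q_{\tau(1)}}-\Gamma_{\Sp}|\le C$. The matrices $\Gamma_{Q_{\tau(t_m)}}-\Gamma_{\Sp}$ are dominated by $C\N(Z)$ and converge to $\Gamma_{Q_\infty}-\Gamma_{\Sp}$.

If $\tau(t_m)<\infty$, then $C\N(Z)\ge t_m$, and hence $2^m\le C\log(e+\N(Z))$. Summing Proposition \ref{phase} over $m$ and using \eqref{goal}, we obtain
\[
\Big|\int F\cdot\psi\,d\sigma\Big|\le\int W|\psi|\,d\sigma,\qquad W=C\big(\log(e+\N)\big)^{\gamma_0},\quad\gamma_0=\log_2\frac{A_0}\delta .
\]
This holds for every $\psi$ satisfying \eqref{psi}. So the weakly compact convex set $\{f\in L^2:|f|\le W\}$ cannot be strictly separated from the closed affine space of $H^2$ solutions. Hence some solution satisfies $|f|\le W$ almost everywhere. Since
\[
W\le C(\log p)^{\gamma_0}+C(1+\N/p),
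\]
Lemma \ref{clock} gives \eqref{Hp} with exponent $\gamma_0$.

For general $g$, apply this to $(g_1,\dots,g_N)(rz)$, with $N$ so large that these data have modulus at least $\delta/2$ on $\overline{\B_n}$. Take a weak limit of the solutions in $H^2(\B_n;\ell^2)$ as $r\to1$ and $N\to\infty$. The limit solves \eqref{bez} and satisfies \eqref{Hp} with exponent $\log_2(2A_0/\delta)$. \qed

\section{Uniformly Transverse Maps}

From now until Section \ref{two}, $n=3$. For a $2\times3$ matrix, let $\mathfrak s$ denote the smaller singular value. For holomorphic $u:\B_3\to\C^2$ put
\[
\T_u(z)=|u(z)|+\mathfrak s(\widetilde Du(z)).
\]
By Cauchy's estimates, $|\T_{u+v}(z)-\T_u(z)|\le3\sup_{D(z)}|v|$.

Fix a maximal set $\mathcal Y\subset\B_3$ with $|\varphi_y(y')|\ge\frac12$ for distinct $y,y'\in\mathcal Y$. The sets $D(y)$, $y\in\mathcal Y$, cover the ball. For finite $Y\subset\mathcal Y$, a \emph{$Y$-sum} is a map
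\[
v(z)=\sum_{y\in Y}\exp\Big(-\Big(\frac{1-\langle z,y\rangle}{1-|y|^2}\Big)^{1/2}\Big)\,\xi_y(\varphi_y(z)),
\]
where each $\xi_y:\C^3\to\C^2$ is affine with coefficients of modulus at most $1$. We call the points of $Y$ its centers.

\begin{lemma}\label{trans}
Let $B\ge2$, $0<t\le1$ and $Y\subset\mathcal Y\cap\{t/B\le1-|y|\le t\}$. The following hold with an absolute constant $C$.
\begin{enumerate}
\item Every $Y$-sum is holomorphic and bounded by $B^C$ on $\{|z|<1+t/(2B)\}$. At $z\in\B_3$, the terms with $d(z,y)\ge\lambda\sqrt t$ contribute at most $B^Ce^{-\lambda/4}$.
\item If $u:\B_3\to\C^2$ is holomorphic and $|u|\le B$, some $Y$-sum $v$ satisfies $\T_{u+v}\ge B^{-C}$ on $\bigcup_{y\in Y}D(y)$.
\end{enumerate}
\end{lemma}

\textbf{Proof}: On $\B_3$ the exponential factor has modulus at most $\exp(-d(z,y)/(2\sqrt t))$. For $\lambda\ge1$, at most $C\lambda^6B^3$ centers have $d(z,y)\le\lambda\sqrt t$. On the larger ball, $\varphi_y$ is uniformly bounded, and $1-\langle z,y\rangle$ has positive real part and modulus at least $\frac12\rho(z^*,y)$, where $z^*=z/\max(1,|z|)$. This proves (1).

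For (2), choose all coefficients independently and uniformly in the unit disc. Let $\eta$ be small and put $\lambda=\eta^{-1/6}$. Let $u_y$ be $u$ plus the terms whose centers $y'$ satisfy $d(y,y')\le\lambda\sqrt t$, and put $U=u_y\circ\varphi_y$. Let $E_y$ be the event that $|U|+\mathfrak s(DU)\le\eta$ somewhere on $\frac12\B_3$.

On $\frac12\B_3$ the first two derivatives of $U$ are at most $B^C$. The term centered at $y$ is $\exp(-(1-\langle x,y\rangle)^{-1/2})\xi_y(x)$. So at a fixed point $x$, the pair $(U(x),DU(x))$ has density at most $C$.

The condition $|U(x)|\le2\eta$ defines a set of volume $C\eta^4$. The condition $\mathfrak s(DU(x))\le2\eta$ puts one row of $DU(x)$ within $C\eta$ of the complex line spanned by the other, and so defines a set of volume at most $B^C\eta^4$. A net of $B^C\eta^{-6}$ points therefore gives $\mathbb P(E_y)\le B^C\eta^2$.

Each $E_y$ is independent of the collection of all but $B^C\lambda^6=B^C\eta^{-1}$ of the other events. The Lov\'asz local lemma \cite{AlSp} says that finitely many events of probability at most $p$, each independent of all but $D$ others, can be avoided simultaneously if $ep(D+1)\le1$. It applies when $\eta$ is a sufficiently large power of $1/B$. By (1), the omitted terms are then at most $B^Ce^{-\lambda/8}$ on $\varphi_y(\frac9{10}\B_3)$, which is negligible compared with $\eta$. \qed

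\medskip
Let $0<\delta\le1/10$ and $\epsilon=\delta/6$. Fix an integer $J\ge\pi/\epsilon$, and define
\[
A_k(x_1,x_2)=x_1(1,e^{2\pi ik/J})+\epsilon x_2(0,1),\qquad \mathcal C=\{w\in\C^2:|w_1|=|w_2|\le\tfrac14\}.
\]

\begin{proposition}\label{map}
There are an absolute constant $0<c_0\le\frac14$ and a holomorphic $G:\B_3\to\C^2$ with the following properties.
\begin{enumerate}
\item[(a)] All values of $G$ lie within $\delta$ of $\mathcal C$.
\item[(b)] $\inf\T_G>0$, and $\mathcal V=G^{-1}(0)$ is nonempty.
\item[(c)] For each $z\in\mathcal V$ and each $k$ modulo $J$, a connected subset of $\mathcal V\cap\{\beta(z,\cdot)\le C_\delta\}$ joins $z$ to a point $z^{(k)}$ with this property. For every $z'\in\mathcal V$ with $|\varphi_{z^{(k)}}(z')|\le c_0$, the map $G$ has a holomorphic right inverse $A_k(c_0\B_2)\to D(z^{(k)})$ that sends $0$ to $z'$.
\end{enumerate}
\end{proposition}

\textbf{Proof}: Let $K$ be large in terms of $\delta$, and put $s(z)=\log_K\frac1{1-|z|}$. In this proof $C$ and $c$ are absolute. We call a quantity \emph{negligible} if, uniformly in $k$, it is smaller than any fixed power of $1/K$ once $K$ is large.

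Start with $G_0=\epsilon(z_2,z_3)$. We construct
\[
G_k=G_{k-1}+A_k\Psi_k+v_k^++v_k^-,
\]
and verify below that each $G_k$ satisfies (a), so that $|G_k|\le1$. The centers are chosen as follows:
\begin{align*}
Y_k&=\{y\in\mathcal Y:D(y)\text{ meets }\{s=k\},\ |G_{k-1}(y)|\le\epsilon\},\\
Y_k^\pm&=\{y\in\mathcal Y:D(y)\text{ meets }\{0\le\pm(s-k)\le\tfrac12\},\ |G_{k-1}(y)|\le3\epsilon\}.
\end{align*}
We apply Lemma \ref{trans} three times.
\begin{itemize}
\item Take $u=0$ and $B$ absolute. We get a multiple $\Psi_k$ of a $Y_k$-sum with $|\Psi_k|\le\frac14$ on $\{|z|<1+cK^{-k}\}$ and $\T_{\Psi_k}\ge c_1$ on $\bigcup_{Y_k}D(y)$. Here $c_1>0$ is absolute.
\item By part (1), all $Y_k^\pm$-sums are at most $K^C$ on $\{|z|<1+cK^{-k-1/2}\}$. Apply part (2) to $G_{k-1}+A_k\Psi_k$ multiplied by a power of $K$. We get $v_k^+$, of modulus at most $1/K$ on that ball, such that $\T_{G_{k-1}+A_k\Psi_k+v_k^+}\ge\eta_1$ on $\bigcup_{Y_k^+}D(y)$. Here $\eta_1=K^{-C_1}$ with $C_1\ge1$.
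\item In the same way we get $v_k^-$, of modulus at most $\eta_1/10$ on that ball, such that $\T_{G_k}\ge\eta_2=K^{-C_2}$ on $\bigcup_{Y_k^-}D(y)$.
\end{itemize}

A holomorphic map bounded by $1$ on $\{|z|<1+t\}$, $t\le1$, varies by at most $Ct^{-1/2}d(z,w)$ between $z,w\in\B_3$, by the Schwarz--Pick lemma. Hence $|G_k(z)-G_k(w)|\le CK^{k/2}d(z,w)+3/K$. With $r_k=K^{-k/2-1/8}$, this gives
\begin{equation}\label{slow}
|G_k(z)-G_k(w)|\le CK^{-1/8}\qquad\text{if }d(z,w)\le r_k .
\end{equation}

\emph{Proof of (a).} Suppose that $|G_k(z)|\ge4\epsilon$. We claim that for all $j\ge k$,
\[
|G_j-G_k(z)|\le\epsilon/2\quad\text{on}\quad\Omega_j=\{z\}\cup\{w:d(z,w)\le(\tfrac12+2^{k-j-1})r_k\}.
\]
For $j=k$, \eqref{slow} gives the bound $\epsilon/4$. If the claim holds for $j$, then no center of level $j+1$ lies in $\Omega_j$. These centers are therefore at $d$-distance at least $2^{k-j-2}r_k$ from $\Omega_{j+1}$. By Lemma \ref{trans}(1), on $\Omega_{j+1}$,
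\[
|G_{j+1}-G_j|\le K^C\exp\big(-c\,2^{k-j}K^{(j-k)/2+1/8}\big).
\]
The sum of these bounds over $j\ge k$ is negligible, which proves the claim.

Now fix any $z$. As long as $|G_k(z)|<4\epsilon$, the value $G_k(z)$ is within $4\epsilon$ of $0\in\mathcal C$. At the first $k$ with $|G_k(z)|\ge4\epsilon$, it is within $5\epsilon$ of $\mathcal C$, since $A_k\Psi_k(z)$ is within $\epsilon/4$ of $\mathcal C$. By the claim, all later values are within $6\epsilon=\delta$ of $\mathcal C$.

\emph{Proof of (b).} Since $d(z,y)^2\ge1-|z|$, Lemma \ref{trans}(1) shows that $G_k$ converges locally uniformly to a map $G$. More precisely, for $k\ge0$,
\begin{equation}\label{tail}
\begin{aligned}
&\sup_{D(z)}|G-G_k|\text{ is negligible}&&\text{if }s(z)\le k,\\
&\sup_{D(z)}|G-G_k-v_{k+1}^-|\text{ is negligible}&&\text{if }s(z)\le k+\tfrac12 .
\end{aligned}
\end{equation}
Let $|s(z)-k|\le\frac12$ with $k\ge1$, and choose $y\in\mathcal Y$ with $z\in D(y)$.

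Suppose first that $|G_{k-1}(y)|\le3\epsilon$. By \eqref{tail}, $\T_G(z)\ge\eta_2/2$ if $s(z)\le k$. If $s(z)\ge k$, the terms $v_k^-$ and $v_{k+1}^-$ each lower $\T$ by at most $3\eta_1/10$, so $\T_G(z)\ge\eta_1/3$.

Suppose instead that $|G_{k-1}(y)|>3\epsilon$. By \eqref{slow}, $|G_{k-1}(z)|>5\epsilon/2$, and all centers of $\Psi_k$ are at $d$-distance more than $r_{k-1}$ from $z$. So $\Psi_k(z)$ is negligible and $|G(z)|\ge2\epsilon$.

Finally, on $\{s\le\frac12\}$ we have $\T_{G_0}\ge\epsilon K^{-1/2}\ge\eta_1$, so $\T_G\ge\eta_1/2$. Since $|G-G_0|\le1/K$ on $\frac12\B_3$, the map $G$ has a zero there.

\emph{Proof of (c).} By (b), $\mathcal V$ is a smooth curve. Given $z\in\mathcal V$ and $s_0>s(z)$, consider the component of $z$ in
\[
\mathcal V\cap\{s<s_0\}\cap\{\rho(\cdot,z)<2(1-|z|^2)\}.
\]
The maximum principle for $(1-\langle\cdot,z\rangle)^{-1}$ gives a boundary point of this component where $\rho(\cdot,z)\le1-|z|^2$. At that point $s=s_0$.

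Choose $k$ in the prescribed class modulo $J$ with $0<k-\frac12-s(z)\le J$. Apply the preceding observation twice. We pass from $z$ to $z''$ with $s(z'')=k-\frac12$, and then to $z^{(k)}$ with $s(z^{(k)})=k$ and $d(z^{(k)},z'')^2\le2K^{1/2-k}$. Both components lie in $\{\beta(z,\cdot)\le C_\delta\}$.

By \eqref{tail}, $|G_{k-1}(z'')|\le1/K$. So \eqref{slow} gives $|G_{k-1}|\le CK^{-1/8}$ on $D(z^{(k)})$. Hence $z^{(k)}\in D(y)$ for some $y\in Y_k$, and
\[
A_k^{-1}G=\Psi_k+O(K^{-1/8}/\epsilon)\quad\text{on }D(z^{(k)}).
\]
For large $K$, the map $A_k^{-1}G\circ\varphi_{z^{(k)}}$ is thus bounded by $1$ on $\frac12\B_3$, vanishes at $0$, and has derivative at $0$ with $\mathfrak s\ge c_1/2$. The implicit function theorem gives (c) with an absolute $c_0$. \qed

\section{Proof of Theorem \ref{lower}}

It suffices to treat $n=3$. For larger $n$, use data that depend only on the first three variables and restrict the solution to $\B_3$.

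Let $G$ be as in Proposition \ref{map}, and put $a=(0,4\delta)$ and $g=a+G$. The distance from $-a$ to $\mathcal C$ is at least $2\sqrt2\,\delta$, so \eqref{data} holds. In this section constants depend only on $\delta$.

Let $f\cdot g=1$. Differentiating this identity and using (b), we get $|f|\le C|\widetilde Df|$ on $\mathcal V$. Consequently
\begin{equation}\label{bloch}
\sup_{D(z)}|f|\le C\sup_{D(z)}|\widetilde Df|,\qquad z\in\mathcal V .
\end{equation}
Fix $z_0\in\mathcal V$ and a large integer $R$. Let $M$ be the supremum of $|f|$ over the sets $D(z)$ with $z\in\mathcal V$ and $\beta(z,z_0)\le CR$. Here $C$ is large enough to include all points used below. We bound $M$ from below. Let $m\ge2$, and now let $\lesssim$ mean inequality up to a factor $C^m$.

\emph{Step 1: charts.} By (b) and the implicit function theorem, each $z\in\mathcal V$ has a chart
\[
\iota_z:\{|x|<2\}\times\{w\in\C^2:|w|<c\}\to D(z),\qquad\iota_z(0,0)=z,\quad G(\iota_z(x,w))=w .
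\]
We take $x$ to be a fixed multiple of one coordinate of $\varphi_z$, chosen measurably in $z$. The maps $\varphi_z\circ\iota_z$ are uniformly bi-Lipschitz. The image of $\iota_z$ contains a Bergman ball of fixed radius about each point $\iota_z(x,0)$ with $|x|\le1$.

Let $f_z^j(x)$ be the homogeneous term of degree $j$ in $w$ of $M^{-1}f(\iota_z(x,w))$. We give these polynomials the $L^2$ norm of the unit sphere of $\C^2$. For $j<m$ this norm is equivalent to the supremum norm up to $C^m$, and $|f_z^j(x)|\lesssim1$.

Let $\mu$ be the probability measure on the unit disc with density proportional to $(1-|x|^2)^{2m+2}$. Put
\[
\sigma^j(z)=f_z^j(0),\qquad v^j(z)^2=\int|f_z^j(x)-f_z^j(0)|^2\,d\mu(x).
\]
The sub-mean value property and Cauchy's estimates give
\[
\frac{|\partial_x^lf_z^j(x)|}{l!}\lesssim(1-|x|)^{-2m-1}v^j(z),\qquad1\le l<m,\quad|x|<1 .
\]

Let $\mathbf s$ be a holomorphic right inverse of $G$ with $\mathbf s(0)=\iota_z(x,0)$, $|x|<1$. Suppose it maps a ball of fixed radius into a set of bounded Bergman diameter. On a smaller fixed ball, $\mathbf s(w)=\iota_z(x+\xi(w),w)$ with $\xi(0)=0$ and $|\xi|\le3$. Expanding in powers of $\xi$, we see that for $j<m$ the term of degree $j$ in $M^{-1}f\circ\mathbf s$ satisfies
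\begin{equation}\label{change}
\big|[M^{-1}f\circ\mathbf s]_j-f_z^j(x)\big|\lesssim(1-|x|)^{-2m-1}\sum_{j'<j}v^{j'}(z).
\end{equation}

\emph{Step 2: the random walk.} Put $z_{i+1}=\iota_{z_i}(x_i,0)$, where the $x_i$ are independent with law $\mu$. Apply \eqref{change} to $\mathbf s=\iota_{z_{i+1}}(0,\cdot)$. For $j<m$ we get
\[
\sigma^j(z_{i+1})=\sigma^j(z_i)+\Delta_i+e_i,\qquad \Delta_i=f_{z_i}^j(x_i)-f_{z_i}^j(0),
\]
where
\[
\E_i\Delta_i=0,\qquad\E_i|\Delta_i|^2=v^j(z_i)^2,\qquad\E_i|e_i|\lesssim\sum_{j'<j}v^{j'}(z_i).
\]
Let $\mathcal E_j^2=R^{-1}\sum_{i<R}\E\,v^j(z_i)^2$. Both $\sigma^j(z_i)+\Delta_i$ and $\sigma^j(z_{i+1})$ are $\lesssim1$. Summing the increments of $\E|\sigma^j(z_i)|^2$ gives
\[
\mathcal E_j^2\le C^m\Big(R^{-1}+\max_{j'<j}\mathcal E_{j'}\Big),
\]
where the maximum is $0$ if $j=0$. By induction, $\mathcal E_j\le2C^mR^{-2^{-j-1}}$. Hence $\mathcal E_j\lesssim R^{-2^{-m}}$ for all $j<m$.

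Let $\ell$ be an integer depending only on $\delta$, to be fixed shortly. Average over $i<R-\ell$ and use the Markov property. We find a possible value $z^*$ of some $z_i$ such that the position $z'$ of the walk $\ell$ steps after $z^*$ satisfies
\begin{equation}\label{quiet}
\E\sum_{j<m}\big(|\sigma^j(z')-\sigma^j(z^*)|+v^j(z')\big)\lesssim R^{-2^{-m}} .
\end{equation}

\emph{Step 3: reaching every direction.} Fix a small $\kappa\le c_0$, and measure distances by $|\varphi_z(w)|$. By (c) and a packing argument, $z^*$ is joined to each of its points $z^{(k)}$ by a chain in $\mathcal V$ with steps at most $\kappa$ and a bounded number of steps. Allowing repetitions, let $\ell$ be this number.

From within $\kappa$ of one point of the chain, the walk moves to within $\kappa$ of the next with probability at least $C^{-m}$. Indeed, for small $\kappa$ this happens when $x_i$ lies in a certain disc of fixed radius inside $\{|x|\le\frac12\}$. So $z'$ is within $c_0$ of $z^{(k)}$ with probability at least $C^{-m}$. For some such $z'$, the sum in \eqref{quiet} is $\lesssim R^{-2^{-m}}$.

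Let $\mathbf s$ be the right inverse through this $z'$ given by (c). The homogeneous terms of $M^{-1}f\circ\mathbf s$ are bounded by $1$ on $A_k(c_0\B_2)$. By \eqref{change} with $x=0$,
\[
|\sigma^j(z^*)(w)|\le1+C^mR^{-2^{-m}},\qquad w\in A_k(c_0\B_2),\quad j<m .
\]
Let $m$ be the largest integer with $C^mR^{-2^{-m}}\le1$. Then $2^m\ge c\log R/\log\log R$.

By the choice of $J$, the sets $A_k(c_0\B_2)$ cover the torus $|w_1|=|w_2|=c_0/2$. The maximum principle and homogeneity show that $H_j=M\sigma^j(z^*)$ satisfies
\[
|H_j(-a)|\le2M(8\delta/c_0)^j,\qquad j<m .
\]

\emph{Step 4: the equation.} We have $f(\iota_{z^*}(0,w))\cdot(a+w)=1$. Hence $H_0\cdot a=1$ and $H_j(w)\cdot a=-H_{j-1}(w)\cdot w$ for $j\ge1$. Taking $w=-a$ gives $H_j(-a)\cdot a=1$ for every $j$. With $j=m-1$ we conclude that
\[
M\ge\Big(\frac{c_0}{8\delta}\Big)^{m-1}\ge c\Big(\frac{\log R}{\log\log R}\Big)^{\log_2(c_0/(8\delta))}\ge c(\log R)^{\log_2(c_0/(16\delta))},
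\]
provided $\delta<c_0/16$. Choose $R$ to be the integer part of a small multiple of $\log\frac1{1-r}$. Then all the sets $D(z)$ used lie in $\{|z|\le r\}$, and \eqref{bloch} gives the stated bound.

Finally, $\sup|\widetilde Df|$ is the Bloch seminorm, and it is dominated by the $BMOA$ seminorm \cite{Zhu}. Both theorems hold with $A=\log_2\max(2A_0,16/c_0)$. \qed

\begin{remark}
The argument in \cite{CSW} transfers an $L^2$ inequality to Carleson norms, giving (4.5) of the arXiv version, and leaves the verification to the reader. In one term the derivative falls on the outer factor $g$ of the Koszul solution. In $L^2$ this term is controlled because $g$ multiplies $H^2$, but $g$ need not multiply $BMO$. This appears to be the gap. The conjecture and the theorem in the last section of \cite{CSW} contain the $BMOA$ statement as the case $p=2$, $\sigma=n/2$, so they fail in that case as well.
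\end{remark}

\section{Dimension Two}\label{two}

In every dimension, a uniform Bloch estimate would already imply the corona theorem for two generators.

\begin{theorem}\label{equiv}
Fix $n$. Suppose that for each $\delta>0$ there is $C_\delta$ such that, for all $g=(g_1,g_2)$ satisfying \eqref{data}, the equation $f\cdot g=1$ has a solution with $\sup|\widetilde Df|\le C_\delta$. Then for all such $g$ it has a bounded solution.
\end{theorem}

Theorem 1.1 of the preprint \cite{PWY} includes a pair on $\B_2$ that satisfies \eqref{data} and has no bounded solution. Given that result, \cite[Theorem 1]{CSW} is false for $n=2$ too.

\medskip
\textbf{Proof}: Fix $g$ and $r<1$, and put $g_r(z)=g(rz)$. For large $k$, take a maximal set of points $\zeta_j\in\Sp$ with $|\langle\zeta_i,\zeta_j\rangle|\le1-B/k$ for $i\ne j$. Consider the polynomial
\[
P(z)=\tfrac12\sum_j\langle z,\zeta_j\rangle^k,
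\]
of the type introduced by Ryll and Wojtaszczyk \cite{RW}. For $z\in\Sp$, at most one $j$ has $1-|\langle z,\zeta_j\rangle|<B/(4k)$, and at most $Cl^{n-1}$ have $1-|\langle z,\zeta_j\rangle|<lB/(4k)$. So for $B=B(n)$ large, $|P|\le1$ and $|P(\zeta_j)|\ge\frac14$. Put
\[
T(x)=I+\frac14\begin{pmatrix}x&x^2\\x^3&x^4\end{pmatrix},\qquad g'=\tfrac23T(P)g_r .
\]
Then $\delta/3\le|g'|\le1$. Let $f'\cdot g'=1$ with $|\widetilde Df'|\le C_{\delta/3}$.

For $|\omega|=1$, consider the arc $z_t=(1-1/k)e^{it/k}\omega\zeta_j$, $0\le t\le2\pi$. It has bounded Bergman length. On it, $P(z_t)=e^{it}P(z_0)$ with $|P(z_0)|\ge\frac1{16}$, and $g_r(z_t)-g_r(z_0)\to0$ uniformly as $k\to\infty$. Hence
\[
|f'(z_0)\cdot T(e^{it}P(z_0))g_r(z_0)|\le C+o(1)|f'(z_0)| .
\]
The Fourier coefficients in $t$ of orders $1$ to $4$ control the four products of a component of $f'(z_0)$ with a component of $g_r(z_0)$. So $|f'(z_0)|\le C$ for large $k$, with $C$ independent of $r$ and $k$.

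Every point of the sphere $|z|=1-1/k$ is at bounded Bergman distance from such a $z_0$. Hence $\frac23T(P)^{\mathsf T}f'$, which solves the equation for $g_r$, is bounded by $C$ on $\{|z|\le1-1/k\}$. Let $k\to\infty$ and then $r\to1$, using normal families. \qed

\end{document}
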